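\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cited}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cU}{\mathcal U}
\newcommand{\cCFK}{\mathcal{CFK}}
\newcommand{\CFK}{\mathit{CFK}}
\newcommand{\HFK}{\mathit{HFK}}
\newcommand{\HFKh}{\widehat{\mathit{HFK}}}
\newcommand{\CFA}{\mathit{CFA}}
\newcommand{\CFDh}{\widehat{\mathit{CFD}}}
\newcommand{\tb}{\operatorname{tb}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\vep}{\varepsilon}

\title{Lagrangian disks in the four-ball can be exotic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The standard Legendrian unknot bounds only one Lagrangian disk, by a theorem of Eliashberg and Polterovich, while other Legendrian knots bound Lagrangian disks that differ topologically. We show that Lagrangian fillings can also be exotic, that is, topologically but not smoothly isotopic. For all $p$ and $N$ we construct a Legendrian knot with $N$ topologically isotopic Lagrangian disk fillings, no two of which are related by a diffeomorphism of the four-ball, even after $p-1$ internal stabilizations. After $p$ stabilizations they all become isotopic. The proof carries Guth's method of cabling disks over to Legendrian satellites.
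\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Eliashberg and Polterovich asked in what ways a Lagrangian surface in a symplectic 4-manifold can be knotted \cite{EP97}. In the simplest setting it cannot be knotted at all. A Lagrangian plane in $\mathbb R^4$ that is flat outside a compact set is Hamiltonian isotopic to a flat plane \cite{EP96}, and so the standard Legendrian unknot has a unique Lagrangian disk filling. In closed 4-manifolds, by contrast, there are homologous Lagrangian tori that are not smoothly isotopic \cite{Vid,FS}.

For exact Lagrangian fillings of Legendrian knots in the standard $B^4$, two kinds of knotting are well known. Fillings can be smoothly isotopic without being Hamiltonian isotopic \cite{EHK}, and this can happen in infinite families \cite{CG}. Fillings can also fail to be isotopic for reasons visible in the topology of their exteriors \cite{Ekh,LT}; see \cite{Bre} for recent work on these exteriors. This leaves a third possibility. Call two surfaces with the same boundary \emph{exotic} if they are isotopic rel boundary topologically but not smoothly. Can two Lagrangian fillings be exotic?

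The closest results we know of are Hayden's exotic symplectic disks and complex curves \cite{Hay1,Hay2} and Teng's exotic Lagrangian planes \cite{Ten}, which are noncompact. We know of no earlier exotic pair of Lagrangian fillings. We show that such pairs exist, and that they can be arbitrarily far apart.

\begin{theorem}\label{thm:main}
For all $p\ge1$ and $N\ge 2$, there is a Legendrian knot in the standard contact $S^3$ with $N$ Lagrangian disk fillings in $B^4$, any two of which have the following properties.
\begin{enumerate}
\item They are topologically isotopic rel boundary.
\item No diffeomorphism of $B^4$ carries one to the other. This remains true after each has been stabilized $m<p$ times, in any way.
\item They become smoothly isotopic rel boundary after $p$ stabilizations.
\end{enumerate}
\end{theorem}

\subsection{Stabilization distance}

To \emph{stabilize} an oriented surface is to surger it along an embedded 3-dimensional 1-handle, compatibly with the orientation. Two slice disks for a knot become isotopic after enough stabilizations \cite{BS}, and the least number needed is their \emph{stabilization distance}. Juh\'asz and Zemke bounded it from below by a quantity $\tau(D,D')$, the $U$-torsion order of the difference of the two classes that the disks define in knot Floer homology \cite{JZ}.

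Guth \cite{Guth} found the first exotic disks at arbitrarily large distance. He computed the effect of satellite operations on these classes using bordered Floer homology, and showed for one exotic pair that $(p,1)$-cabling raises $\tau$ from $1$ to $p$. His two disks are exchanged by a symmetry of the ball. In Theorem \ref{thm:main} the diffeomorphism is allowed to move the boundary.

\subsection{Legendrian satellites}

Our starting point is that Guth's method is compatible with the Lagrangian condition. The $(p,1)$-cable and the positive Whitehead double both have Legendrian models that take the standard unknot to itself. They therefore act on Lagrangian disks. We apply them to sums of the two Lagrangian fillings of the mirror of $9_{46}$.

Whitehead doubling removes the topological difference between disks. By a theorem of Guth, Hayden, Kang and Park \cite{GHKP}, it preserves the difference seen by knot Floer homology. Cabling then enlarges that difference, in the following way.

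\begin{theorem}\label{thm:cable}
If $D$ and $D'$ are slice disks for the same knot, then their $(p,1)$-cables satisfy
\[
\tau\big(C_p(D),C_p(D')\big)\ \ge\ p\cdot\tau(D,D').
\]
\end{theorem}

This is a general form of Guth's computation, and we derive it from his satellite formula. Exotic Whitehead doubles of disks, and the use of cables to make them survive stabilization, are due to \cite{GHKP} in the smooth setting. What we add is the Lagrangian realization, together with an analysis of symmetries that gives part (2) of Theorem \ref{thm:main}.

The phenomenon occurs in every genus.

\begin{theorem}\label{thm:genus}
Let $\Lambda$ be the knot of Theorem \ref{thm:main}, and let $\Lambda'$ be any Legendrian knot with an orientable exact Lagrangian filling of genus $g$. Then $\Lambda\#\Lambda'$ has $N$ exact Lagrangian fillings of genus $g$ that are pairwise exotic. No two become smoothly isotopic rel boundary after fewer than $p$ stabilizations.
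\end{theorem}

The knot $\Lambda$ depends on $N$. Our invariants take values in a finite set, so they cannot decide whether one Legendrian knot has infinitely many exotic fillings.

\section{Preliminaries}

In this section we define the disks of Theorem \ref{thm:main} and show that they are Lagrangian. We also prove parts (1) and (3) of the theorem.

\subsection{Satellite disks}

A properly embedded disk in a 4-ball is \emph{trivial} if it can be isotoped into the boundary sphere rel boundary. An unknot bounds a trivial disk, which is unique up to isotopy rel boundary. Together with Cerf's theorem \cite{Cerf}, this shows that a diffeomorphism between the boundaries of two trivial ball-disk pairs extends to the pairs.

A pattern $P\subset S^1\times D^2$ is \emph{unknotted} if the satellite of the unknot with pattern $P$ is the unknot. Let $D$ be a slice disk for a knot $J$. Its tubular neighborhood $\nu(D)=D\times D^2$ is a 4-ball, which meets $S^3$ in the Seifert-framed solid torus $\nu(J)$. If $P$ is unknotted, then $P(J)\subset\nu(J)$ is an unknot in the 3-sphere $\partial\nu(D)$.

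\begin{defn}
The \emph{satellite disk} $P(D)$ is the trivial disk in $\nu(D)$ bounded by $P(J)$.
\end{defn}

Equivalently, puncture $D$ to obtain a concordance from the unknot, form the satellite concordance, and cap it off with a trivial disk. A satellite of a trivial disk is trivial. Hence $Q(P(D))=(Q\circ P)(D)$ for unknotted patterns $P$ and $Q$.

\begin{lemma}\label{lem:top}
Let $P$ be an unknotted pattern of winding number zero. For any slice disks $D$ and $D'$ of $J$, the disks $P(D)$ and $P(D')$ are topologically isotopic rel boundary.
\end{lemma}

\begin{proof}
The exterior of $P(D)$ is the union of the exterior of $D$ and a copy of $S^1\times B^3$, glued along the solid torus $D\times\partial D^2$. The core of this solid torus is a meridian of $D$, so it normally generates the fundamental group of the first piece. It is null-homotopic in the second piece, because the winding number is zero. Thus the exterior of $P(D)$ has fundamental group $\Z$, and likewise for $P(D')$. Two slice disks for the same knot whose exteriors have fundamental group $\Z$ are topologically isotopic rel boundary \cite[Theorem 1.2]{CP}.
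\end{proof}

\subsection{The examples}\label{sec:examples}

Let $K_0$ be the pretzel knot $P(-3,3,-3)$, with the convention that the crossings in the two outer columns are positive. This is the mirror of $9_{46}$. It bounds a genus one Seifert surface made of two disks and three twisted bands. On this surface, let $a_1$ be the curve through the left and middle bands, and $a_2$ the curve through the right and middle bands. Both curves are unknotted and have surface framing zero. Pushing the surface into $B^4$ and compressing it along a trivial disk bounded by $a_j$ gives a slice disk $D_j$.

We use two known facts about $K_0$.

\begin{enumerate}
\item[(K1)] It has a Legendrian representative $\Lambda_0$ with two decomposable Lagrangian fillings, obtained by pinching one or the other outer band. Smoothly these fillings are $D_1$ and $D_2$ \cite{Ekh,LT}.
\item[(K2)] It is hyperbolic and chiral, and its symmetry group is $\Z/2\oplus\Z/2$ \cite{HW}; see also \cite{AR}.
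\end{enumerate}

The three nontrivial symmetries are the half-turns about the three axes of the standard pretzel diagram, and they preserve the Seifert surface. The axis running across the three columns misses $K_0$. The corresponding half-turn preserves the orientation of $K_0$ and each curve $a_j$. The other two half-turns are strong inversions, and they exchange $a_1$ and $a_2$. Consequently:

\begin{enumerate}
\item[(K3)] A symmetry of $K_0$ preserves each of $D_1$ and $D_2$ if it preserves the orientation of $K_0$, and exchanges them otherwise.
\end{enumerate}

Fix $k\ge2$, and let $K_k$ be the connected sum of $k$ coherently oriented copies of $K_0$. For $\vep\in\{1,2\}^k$, it bounds the disk
\[
D_\vep=D_{\vep_1}\natural\cdots\natural D_{\vep_k}.
\]
Let $W$ be the untwisted Whitehead pattern with positive clasp, and let $C_p$ be the $(p,1)$-cable pattern. In particular, $C_1$ is the core. Both $W$ and $C_p$ are unknotted. Our examples are
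\[
K=C_p(W(K_k)),\qquad L_\vep=C_p(W(D_\vep)).
\]
Since $C_p\circ W$ has winding number zero, Lemma \ref{lem:top} shows that all the $L_\vep$ are topologically isotopic rel boundary.

\subsection{Lagrangian satellites}

Let $\cU$ be the Legendrian unknot with $\tb=-1$. A Lagrangian concordance from $\cU$ to a Legendrian knot $\Lambda$, capped off with the flat disk, is a Lagrangian disk filling of $\Lambda$. Every decomposable disk filling arises this way. If there is such a concordance, then $\tb(\Lambda)=-1$ \cite{Cha}.

A Legendrian knot $Q\subset J^1S^1$ of winding number $w$ determines a Legendrian satellite $S(\Lambda,Q)$. It is formed using the contact framing, and it satisfies
\[
\tb(S(\Lambda,Q))=w^2\tb(\Lambda)+\tb(Q).
\]
Cornwell, Ng and Sivek \cite{CNS} show that a Lagrangian concordance from $\Lambda_-$ to $\Lambda_+$ induces one from $S(\Lambda_-,Q)$ to $S(\Lambda_+,Q)$. It is obtained by placing the cylinder over $Q$ in a Weinstein neighborhood of the given concordance.

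\begin{lemma}\label{lem:lagsat}
Suppose that $S(\cU,Q)$ is smoothly unknotted and has $\tb=-1$. Let $P$ be the smooth pattern obtained from $Q$ by adding a left-handed full twist. If a Lagrangian concordance from $\cU$ to $\Lambda$ gives the disk $D$, then there is a Lagrangian concordance from $\cU$ to $S(\Lambda,Q)$ that gives the disk $P(D)$.
\end{lemma}

\begin{proof}
By \cite{EF}, the knot $S(\cU,Q)$ is Legendrian isotopic to $\cU$. By \cite{Cha}, this isotopy is realized by a Lagrangian concordance that is smoothly isotopic to its trace. Follow this concordance by the satellite of the given one.

At both ends of the given concordance, the contact framing is one less than the Seifert framing. So smoothly the second piece is the satellite concordance with pattern $P$. The first piece, capped off with the flat disk, is a trivial disk.
\end{proof}

\begin{prop}\label{prop:lag}
The knot $K$ has a Legendrian representative $\Lambda$ such that every $L_\vep$ is smoothly isotopic rel boundary to a Lagrangian filling of $\Lambda$.
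\end{prop}

\begin{proof}
A Legendrian connected sum is obtained from the split union of its summands by Lagrangian saddles \cite{EHK}. So by (K1), each $D_\vep$ is a decomposable filling of $\Lambda_k=\#^k\Lambda_0$. It remains to find Legendrian models for the two patterns.

Define $Q_W$ by the following front. Two horizontal, oppositely oriented strands run around the circle. They first cross each other twice. They are then cut and rejoined in the usual Legendrian clasp, in which a right cusp and a left cusp overlap with two crossings. The first two crossings are negative and the clasp crossings are positive. There is one right cusp, so $\tb(Q_W)=-1$. The first two crossings form a right-handed full twist, so the associated smooth pattern is $W$. Since $w=0$, the unknot $S(\cU,Q_W)$ has $\tb=-1$.

Define $Q_p$ to be the closure of the positive braid $(\sigma_1\cdots\sigma_{p-1})^{p+1}$, drawn without cusps. It has $w=p$ and $\tb(Q_p)=p^2-1$. Removing one full twist leaves $\sigma_1\cdots\sigma_{p-1}$, so the associated smooth pattern is $C_p$. The unknot $S(\cU,Q_p)$ has $\tb=-p^2+(p^2-1)=-1$.

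Now apply Lemma \ref{lem:lagsat} twice, and set $\Lambda=S(S(\Lambda_k,Q_W),Q_p)$.
\end{proof}

\subsection{An upper bound}

\begin{prop}\label{prop:upper}
There is a genus $p$ surface in $B^4$ that is a $p$-fold stabilization of every $L_\vep$, up to isotopy rel boundary.
\end{prop}

\begin{proof}
In the solid torus $\nu(K_k)$, the knot $W(K_k)$ bounds a genus one surface $G$. This surface is the plumbing of a Hopf band with an untwisted annulus around the core. Join $p$ parallel copies of $G$ by $p-1$ half-twisted bands near their boundaries. The result is a genus $p$ Seifert surface $G_p\subset\nu(K_k)$ for $K$.

Now regard $\nu(K_k)$ as a subset of the 3-sphere $\partial\nu(D_\vep)$. There the annulus is unknotted and untwisted, so $G$ compresses to a disk. Compressing the $p$ copies in turn, along parallel disks, turns $G_p$ into a disk spanning $K$. When this disk is pushed into $\nu(D_\vep)$, it becomes $L_\vep$. Hence $G_p$, pushed into $\nu(D_\vep)$, is a $p$-fold stabilization of $L_\vep$. Since $G_p$ lies in $S^3$, the pushed-in surface does not depend on $\vep$.
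\end{proof}

\section{Floer-theoretic background}

We work over $\F=\Z/2$. Let $\cCFK(J)$ be the knot Floer complex over $\F[U,V]$, bigraded by $(\gr_U,\gr_V)$. Setting $V=0$ gives the complex $\CFK^-(J)$, with homology $\HFK^-(J)$. Setting $U=V=0$ gives a complex with homology $\HFKh(J)$.

\subsection{Classes of surfaces}

Let $\Sigma\subset B^4$ be a connected oriented surface with boundary $J$. Decorate it so that the $z$-region is a bigon. Zemke's cobordism maps \cite{Zem1} then give a class $T_\Sigma\in H_*(\cCFK(J))$. We denote its images by $t_\Sigma\in\HFK^-(J)$ and $\hat t_\Sigma\in\HFKh(J)$. These classes have the following properties.

\begin{enumerate}
\item[(F1)] They are invariant under diffeomorphisms of $B^4$ that fix the boundary pointwise \cite{Zem1}.
\item[(F2)] The class $t_\Sigma$ is nontorsion and has Alexander grading $-g(\Sigma)$. For a disk $D$, the class $T_D$ is nontorsion of bigrading $(0,0)$, and $\hat t_D\ne0$ \cite{JM,Zem2}.
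\item[(F3)] A stabilization multiplies $t_\Sigma$ by $U$ \cite{JZ}.
\item[(F4)] Under the K\"unneth equivalence, the class of a boundary connected sum is the tensor product of the classes of its summands \cite{Zem3}.
\end{enumerate}

For two disks with the same boundary, set
\[
\tau(D,D')=\min\{n\ge0: U^n(t_D+t_{D'})=0\}.
\]
If $\hat t_D\ne\hat t_{D'}$, then $\tau(D,D')\ge1$.

\subsection{Equivariant Floer homology}

The complex $\cCFK(J)$ carries a conjugation map $\iota_J$, and $\iota_JT_D=T_D$ for every slice disk $D$ \cite{Zem3}. A strong inversion $\sigma$ of $J$ induces a map $\sigma_J$, and $\sigma_JT_D=T_{\sigma D}$ \cite[Lemma 7.9]{DMS}.

If $J$ has genus one, then $+1$-surgery is a large surgery. The homology of the Alexander grading zero part of $\cCFK(J)$ is therefore $\mathit{HF}^-(S^3_1(J))$. This identification takes $\iota_J$ and $\sigma_J$ to the actions of conjugation and of the induced involution \cite{HM,Mal}. We normalize gradings so that the generator of $\mathit{HF}^-(S^3)$ has degree zero.

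The manifold $S^3_1(K_0)$ is the boundary of the Akbulut cork. We need the following result of Dai, Hedden and Mallick.

\begin{cited}[\cite{DHM}]\label{thm:DHM}
There is a strong inversion $\sigma$ of $K_0$ such that no nontorsion class of degree zero in $\mathit{HF}^-(S^3_1(K_0))$ is fixed by both $\sigma$ and $\iota$.
\end{cited}

The chirality of $K_0$ matters here. Changing one positive crossing in each outer column turns $K_0$ into the figure-eight knot. The obstruction comes from the resulting equivariant negative definite cobordism from $S^3_1(K_0)$ to $\Sigma(2,3,7)$.

\subsection{Satellites}

The first result below is the satellite formula on which our argument rests.

\begin{cited}[{\cite[Theorem 2]{Guth}}]\label{thm:Guth}
For a concordance $C$ from $J_0$ to $J_1$, there is a type D morphism
\[
F\colon\CFDh(S^3-J_0)\to\CFDh(S^3-J_1)
\]
with the following property. For every pattern $P$, the pairing equivalences
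\[
\CFA^-(P)\boxtimes\CFDh(S^3-J_i)\simeq\CFK^-(P(J_i))
\]
of \cite{LOT} identify $\id\boxtimes F$, up to homotopy, with the map induced by the satellite concordance $P(C)$.
\end{cited}

\begin{cited}[\cite{GHKP}]\label{thm:GHKP}
If $D$ and $D'$ are slice disks for the same knot and $\hat t_D\ne\hat t_{D'}$, then $\hat t_{W(D)}\ne\hat t_{W(D')}$.
\end{cited}

\section{Classes of the Whitehead doubles}

We first separate the two fillings of $\Lambda_0$. The argument is the one used for a different knot in \cite{DMS,Guth}.

\begin{lemma}\label{lem:base}
We have $\hat t_{D_1}\ne\hat t_{D_2}$.
\end{lemma}

\begin{proof}
The group $\HFKh(K_0)$ is supported on the diagonal $\gr_U+\gr_V=0$ \cite{BG}. Choose a model for $\cCFK(K_0)$ whose differential vanishes modulo $(U,V)$. Each of $U$, $V$ and the differential lowers $\gr_U+\gr_V$ by two. So in bigrading $(0,0)$ there are no nonzero boundaries and no nonzero elements of the submodule generated by multiples of $U$ and $V$. It follows that the homology of $\cCFK(K_0)$ in bigrading $(0,0)$ injects into $\HFKh(K_0)$.

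Suppose that $\hat t_{D_1}=\hat t_{D_2}$. Then $T_{D_1}=T_{D_2}$. By (K3), every strong inversion exchanges $D_1$ and $D_2$, and so it fixes this common class. Conjugation fixes the class as well. Since $K_0$ has genus one, we obtain a nontorsion class of degree zero in $\mathit{HF}^-(S^3_1(K_0))$ that is fixed by both maps. This contradicts Theorem \ref{thm:DHM}.
\end{proof}

\begin{prop}\label{prop:Wh}
If $\vep\ne\vep'$, then $\tau(W(D_\vep),W(D_{\vep'}))\ge1$.
\end{prop}

\begin{proof}
The vectors $\hat t_{D_1}$ and $\hat t_{D_2}$ are nonzero and distinct. Since the field is $\F$, they are linearly independent. By (F4), the classes
\[
\hat t_{D_\vep}=\hat t_{D_{\vep_1}}\otimes\cdots\otimes\hat t_{D_{\vep_k}}
\]
are therefore pairwise distinct. Now apply Theorem \ref{thm:GHKP}.
\end{proof}

\section{Cabling and bordered Floer homology}

In this section we prove Theorem \ref{thm:cable}. We do not need to compute the whole complex of the cable, because a quotient of it already detects the torsion.

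Let $A_p=\CFA^-(C_p)$. This module is computed in \cite{Hom,Pet}, and we use only the following features of it.

\begin{enumerate}
\item[(A1)] It is free over $\F[U]$ on a generator $\alpha$ in the idempotent $\iota_0$ and generators $\beta_1,\dots,\beta_{2p-2}$ in the idempotent $\iota_1$.
\item[(A2)] The $\beta_i$ span an $\mathcal A_\infty$-submodule.
\item[(A3)] Apart from the unit, the only operations from $\alpha$ to a multiple of $\alpha$ are
\[
m_{3+j}(\alpha,\rho_3,\underbrace{\rho_{23},\dots,\rho_{23}}_{j},\rho_2)=U^{p(j+1)}\alpha,\qquad j\ge0.
\]
\end{enumerate}

For $p=1$ this describes the module $A_1$ of the core, whose only generator is $\alpha$.

For an $\F[U]$-module $M$, let $M^{(p)}$ be its extension of scalars along the map $\F[U]\to\F[U]$ given by $U\mapsto U^p$. This extension is free. It therefore commutes with taking homology. Moreover, if $x\in M$ has annihilator $(U^m)$, then $x\otimes1\in M^{(p)}$ has annihilator $(U^{pm})$.

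\begin{prop}\label{prop:quot}
For every slice knot $J$, there is an $\F[U]$-linear map
\[
q_*\colon\HFK^-(C_p(J))\longrightarrow\HFK^-(J)^{(p)}
\]
such that $q_*(t_{C_p(D)})=t_D\otimes1$ for every slice disk $D$ of $J$.
\end{prop}

\begin{proof}
By (A2) and (A3), setting the $\beta_i$ equal to zero defines a strict morphism $q\colon A_p\to A_1^{(p)}$. Let $N=\CFDh(S^3-J)$. Then
\[
q\boxtimes\id\colon A_p\boxtimes N\longrightarrow A_1^{(p)}\boxtimes N=(A_1\boxtimes N)^{(p)}
\]
is a chain map. By the pairing theorem, it induces a map $q_*$ between the groups in the statement. This map does not depend on $D$.

Let $N_0$ be the type D structure of the unknot exterior. It has one generator $v$, in the idempotent $\iota_0$, with $\delta^1v=\rho_{12}v$. By (A1), both $A_p\boxtimes N_0$ and $A_1\boxtimes N_0$ are free of rank one on $\alpha\otimes v$.

View $D$ as a concordance from the unknot, and let $F\colon N_0\to N$ be given by Theorem \ref{thm:Guth}. Applying that theorem to the patterns $C_p$ and $C_1$, we obtain
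\[
t_{C_p(D)}=[(\id_{A_p}\boxtimes F)(\alpha\otimes v)],\qquad
t_D=[(\id_{A_1}\boxtimes F)(\alpha\otimes v)].
\]
Since $q$ is strict, $q\boxtimes\id$ commutes with $\id\boxtimes F$. It also takes $\alpha\otimes v$ to $\alpha\otimes v$. Hence $q_*(t_{C_p(D)})=t_D\otimes1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cable}]
Let $m=\tau(D,D')$, so that $t_D+t_{D'}$ has annihilator $(U^m)$. By Proposition \ref{prop:quot}, the map $q_*$ takes $t_{C_p(D)}+t_{C_p(D')}$ to $(t_D+t_{D'})\otimes1$. The latter class has annihilator $(U^{pm})$. So no smaller power of $U$ annihilates $t_{C_p(D)}+t_{C_p(D')}$.
\end{proof}

Combining Theorem \ref{thm:cable} with Proposition \ref{prop:Wh} gives
\begin{equation}\label{eq:order}
U^{p-1}\,(t_{L_\vep}+t_{L_{\vep'}})\ne0\qquad\text{whenever }\vep\ne\vep'.
\end{equation}

\section{Inequivalent Lagrangian disks}

Equation \eqref{eq:order} obstructs diffeomorphisms that fix the boundary. To treat all diffeomorphisms, we determine how the symmetries of $K$ act on the disks $L_\vep$.

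Say that $\vep$ and $\vep'$ are \emph{related} if $\vep'$ is obtained from $\vep$ by permuting the entries and then possibly exchanging $1$ and $2$ in all entries at once.

\begin{lemma}\label{lem:sym}
Let $\varphi$ be a diffeomorphism of $S^3$ with $\varphi(K)=K$. For every $\vep$, it extends to a diffeomorphism of $B^4$ that carries $L_\vep$ to $L_{\vep'}$, for some $\vep'$ related to $\vep$.
\end{lemma}

\begin{proof}
We may change $\varphi$ by an isotopy preserving $K$, since such an isotopy extends over a collar of the pair $(B^4,L_\vep)$.

The JSJ pieces of the exterior of $K$ are a cable space (absent when $p=1$), the Whitehead link exterior, a composing space, and $k$ copies $E_1,\dots,E_k$ of the exterior of $K_0$; see \cite{Bud}. The $E_i$ are the only pieces with connected boundary. Together with the adjacent composing space, they form the exterior $E$ of $K_k$. After an isotopy, $\varphi$ therefore preserves $E$ and satisfies $\varphi(E_i)=E_{\pi(i)}$ for some permutation $\pi$. Since $K_0$ is chiral, $\varphi$ preserves orientation.

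The meridians of the $E_i$ all represent the same generator of $H_1(E)=\Z$, and $\varphi$ acts on this group by a sign $s$. By (K2), each map $\varphi\colon E_i\to E_{\pi(i)}$ is isotopic to the restriction of a symmetry of $K_0$. This symmetry preserves the orientation of $K_0$ exactly when $s=1$. Define
\[
\vep'_{\pi(i)}=\begin{cases}\vep_i&\text{if }s=1,\\ 3-\vep_i&\text{if }s=-1.\end{cases}
\]
Then $\vep'$ is related to $\vep$.

We now decompose the ball. Write $B^4=B_0\natural B_1\natural\cdots\natural B_k$, where $B_0$ contains a trivial disk and $B_i$ contains $D_{\vep_i}$. Take the boundary sums inside tubular neighborhoods of the disks. Let $X_i\subset B_i$ be the exterior of $D_{\vep_i}$, so that $X_i\cap S^3=E_i$. Let $Z$ be the closure of the complement of $X_1\cup\dots\cup X_k$. Then $Z$ is a 4-ball, and it meets each $X_i$ in the solid torus $D_{\vep_i}\times\partial D^2$. The disk $D_\vep$ is trivial in $Z$, and hence so is its satellite $L_\vep$. Define $X_i'$ and $Z'$ in the same way for $\vep'$.

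By (K3), each map $\varphi\colon E_i\to E_{\pi(i)}$ extends to a diffeomorphism $X_i\to X'_{\pi(i)}$ that matches the solid tori. These extensions, together with $\varphi$ on the rest of $S^3$, define a diffeomorphism $(\partial Z,K)\to(\partial Z',K)$. Both $(Z,L_\vep)$ and $(Z',L_{\vep'})$ are trivial ball-disk pairs, so this diffeomorphism extends over them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $k=2N$. For $j=0,\dots,N-1$, choose a sequence $\vep$ with exactly $j$ entries equal to $2$. No two of these $N$ sequences are related. By Proposition \ref{prop:lag}, the corresponding disks $L_\vep$ may be taken to be Lagrangian fillings of one Legendrian knot $\Lambda$. Part (1) follows from Lemma \ref{lem:top}, and part (3) follows from Proposition \ref{prop:upper}.

For part (2), let $\vep$ and $\eta$ be two of the chosen sequences, and let $0\le m<p$. Suppose that a diffeomorphism $f$ of $B^4$ carries an $m$-fold stabilization $\Sigma$ of $L_\vep$ to an $m$-fold stabilization $\Sigma'$ of $L_\eta$.

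By Lemma \ref{lem:sym}, there is a diffeomorphism $h$ of $B^4$ that agrees with $f$ on $S^3$ and carries $L_\vep$ to $L_{\vep'}$, where $\vep'$ is related to $\vep$. Then $h(\Sigma)$ is an $m$-fold stabilization of $L_{\vep'}$. The diffeomorphism $f\circ h^{-1}$ fixes $S^3$ pointwise and carries $h(\Sigma)$ to $\Sigma'$. By (F1) and (F3),
\[
U^m\,t_{L_{\vep'}}=U^m\,t_{L_\eta}.
\]
Since $m\le p-1$, equation \eqref{eq:order} forces $\vep'=\eta$. So $\vep$ and $\eta$ are related, and hence equal.
\end{proof}

\section{Fillings of higher genus}

\begin{proof}[Proof of Theorem \ref{thm:genus}]
Let $F$ be the given filling of $\Lambda'$, and let $J$ be the smooth type of $\Lambda'$. Join $L_\vep$ to $F$ by the Lagrangian saddle that forms the connected sum. This gives an exact Lagrangian filling $L_\vep\natural F$ of $\Lambda\#\Lambda'$, of genus $g$. The topological isotopies between the $L_\vep$ extend to these fillings.

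We claim that $t_F$ generates a free summand of $\HFK^-(J)$. By \cite{Cha} we have $\tb(\Lambda')=2g-1$. Plamenevskaya's inequality \cite{Pla} then shows that the Ozsv\'ath--Szab\'o invariant of $J$ satisfies $\tau(J)\ge g$. Since $\tau(J)$ is at most the slice genus, $\tau(J)=g$. The quotient of $\HFK^-(J)$ by its torsion submodule is free of rank one, with generator in Alexander grading $-\tau(J)$. By (F2), the class $t_F$ is nontorsion and lies in this grading. This proves the claim.

It follows that there is an $\F[U]$-linear chain map $\lambda\colon\CFK^-(J)\to\F[U]$ that sends $t_F$ to $1$. By (F4), the map $\id\otimes\lambda$ sends $t_{L_\vep\natural F}$ to $t_{L_\vep}$. Equation \eqref{eq:order} therefore gives
\[
U^{p-1}\,(t_{L_\vep\natural F}+t_{L_{\vep'}\natural F})\ne0\qquad\text{whenever }\vep\ne\vep'.
\]
By (F1) and (F3), no two of these fillings become smoothly isotopic rel boundary after fewer than $p$ stabilizations.
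\end{proof}

\end{document}
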